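# The sharp singularity threshold for Gaussian fluctuations of mean-field diffusions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ Brownian particles on the $d$-dimensional torus with independent initial positions. They interact in the mean-field scaling through a repulsive potential $\kappa|x|^{-s}$, $0<s<d$, and an arbitrary smooth force. A central limit theorem for the empirical measure was known for $s<d/2$. We show that the true threshold is $s=2d/3$, and we identify the leading deviation from the McKean–Vlasov limit for every $s<d$. Below the threshold, the functional central limit theorem holds. At the threshold, the Gaussian limit acquires an explicit mean. Above it, the deviation has order $N^{1-d/s}$ and is deterministic. For $s>d/2$ we also find the exact asymptotics of the relative entropy and of the modulated partition function.

## 1. Introduction

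### 1.1 The problem

Central limit theorems (CLTs) for McKean–Vlasov particle systems with bounded regular coefficients are classical [5, 13]. Podolskij and Wunderlich [9] recently treated coefficients with polynomial growth. They use a backward equation to write the fluctuation as a martingale plus a quadratic remainder, and impose conditions that make the remainder negligible.

The basic physical interactions are unbounded for a different reason: they are singular at short distance. We determine exactly when the remainder is negligible for these interactions, and we compute it when it is not.

Let $\mathbb T=\mathbb R^d/\mathbb Z^d$ with $d\ge1$. Fix $0<s<d$ and $\kappa,T>0$, and put $G(z)=\kappa|z|^{-s}$. We assume:

* $g$ is even and smooth on $\mathbb T\setminus\{0\}$, and $g-G$ extends smoothly near $0$;
* $B\in C^\infty(\mathbb T^2;\mathbb R^d)$;
* $\rho_0$ is a smooth positive probability density.

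Consider
$$dX_i=-\frac1N\sum_{j\ne i}\nabla g(X_i-X_j)\,dt+\frac1N\sum_jB(X_i,X_j)\,dt+\sqrt2\,dW_i ,\tag{1.1}$$
where the $X_i(0)$ are independent with law $\rho_0$. Any positive temperature reduces to this one by rescaling time. Let $f^N_t$ be the joint law and $\mu^N_t=N^{-1}\sum_i\delta_{X_i(t)}$. With $B\rho=\int B(\cdot,y)\rho(dy)$, the mean-field equation is
$$\partial_t\rho=\Delta\rho+\operatorname{div}\big(\rho(\nabla g*\rho-B\rho)\big).\tag{1.2}$$
Both equations are globally well posed, and $\rho$ is smooth and positive (Lemma 3.1 and the Appendix).

For a symmetric kernel $K$ and a density $\rho$, define the *modulated energy* and its partition function by
$$U[K]=\frac N2\iint_{x\ne y}K\,d(\mu^N-\rho)^{\otimes2},\qquad Z(K)=\int e^{-U[K]}\,d\rho^{\otimes N}.$$
We identify $g$ with the kernel $g(x-y)$, and write $H(\cdot\,|\,\cdot)$ for the unnormalized relative entropy.

### 1.2 Previous results

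The mean-field limit for Riesz interactions follows from Serfaty's modulated energy [12] and the modulated free energy of Bresch, Jabin and Wang [1]. The optimal pointwise commutator estimates give $H(f^N_t|\rho_t^{\otimes N})\lesssim N^{s/d}$; see [2, 7]. They bound the quadratic remainder by $N^{s/d-1}$, which is $o(N^{-1/2})$ only for $s<d/2$.

Wang, Zhao and Zhu [15] proved a CLT for singular kernels including the Biot–Savart kernel. To our knowledge, the best results for Riesz diffusions are those of Wang and Zhao [14] and of Delgadino, Gvalani and Rosenzweig [3]. For $s<d/2$, they prove bounds on $Z(g)$ and on the relative entropy that are uniform in $N$, together with finite-dimensional dynamical CLTs.

For $s\ge d/2$ the potential is not locally square integrable, and $Z(g)$ diverges [3, 4]. The lower bound in [3] for $s>d/2$ is $\log Z(g)\ge c(\log N)^{2-d/s}-C$, which those authors do not expect to be optimal. It is noted in [14] that $N$-dependent upper bounds remain available.

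Thus both existing approaches to the CLT stop at $s=d/2$.

### 1.3 Results

Set
$$\varepsilon=N^{-1/s},\qquad \delta=N\varepsilon^d=N^{1-d/s},\qquad a_N=\begin{cases}1,&s<d/2,\\ \log N,&s=d/2,\\ N^{2-d/s}=N\delta,&s>d/2.\end{cases}$$
Let $\vartheta(u)=e^{-u}-1+u$. For $d/2<s<d$, put
$$\mathfrak b=\int_{\mathbb R^d}\vartheta(G(z))\,dz=\frac{|\mathbb S^{d-1}|}{s}\,\Gamma(-d/s)\,\kappa^{d/s}\in(0,\infty).$$

The adjoint of the linearization of (1.2) is
$$\mathcal A_t\varphi=\Delta\varphi+(B\rho_t-\nabla g*\rho_t)\cdot\nabla\varphi+g*\operatorname{div}(\rho_t\nabla\varphi)+\int B(y,\cdot)\cdot\nabla\varphi(y)\rho_t(y)\,dy .$$
Let $t\mapsto P_{t,t_1}\varphi$ solve $(\partial_t+\mathcal A_t)P_{t,t_1}\varphi=0$ with $P_{t_1,t_1}\varphi=\varphi$. Let $\eta$ be the centred Gaussian process for which $\mathbb E\langle\varphi_1,\eta_{t_1}\rangle\langle\varphi_2,\eta_{t_2}\rangle$ equals
$$\operatorname{Cov}_{\rho_0}(P_{0,t_1}\varphi_1,P_{0,t_2}\varphi_2)+2\int_0^{t_1\wedge t_2}\langle\nabla P_{t,t_1}\varphi_1\cdot\nabla P_{t,t_2}\varphi_2,\rho_t\rangle\,dt .$$
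For $s>d/2$, let $\rho^{(1)}$ solve
$$\partial_t\rho^{(1)}=\mathcal A_t^*\rho^{(1)}-\frac{\mathfrak b}2\Delta(\rho_t^2),\qquad\rho^{(1)}_0=0.\tag{1.3}$$

**Theorem 1.** *There is $m=m(d)$ such that the following hold in $\mathcal C=C([0,T];H^{-m}(\mathbb T))$.*

1. *If $s<2d/3$, then $\sqrt N(\mu^N-\rho)\to\eta$ in law.*
2. *If $s=2d/3$, then $\sqrt N(\mu^N-\rho)\to\eta+\rho^{(1)}$ in law.*
3. *If $2d/3<s<d$, then $\mathbb E\big\|N^{d/s-1}(\mu^N-\rho)-\rho^{(1)}\big\|_{\mathcal C}\to0$.*

By (1.3), $\rho^{(1)}$ vanishes identically only if $\rho_t\equiv1$. So for every nonconstant $\rho_0$, **the centred CLT holds if and only if $s<2d/3$.** By continuous mapping, the three limits carry over to the time-integrated functionals studied in [9], for smooth test functions.

For the Coulomb potential ($s=d-2$), the CLT holds in dimensions $3$, $4$ and $5$, is biased in dimension $6$, and fails in dimensions $d\ge7$. It holds for the potential $1/|x|$ in the plane. The inverse-square potential in three dimensions is critical.

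**Theorem 2.** *For all $0<s<d$, we have $\sup_{t\le T}H(f^N_t|\rho_t^{\otimes N})\le Ca_N$. If $s>d/2$, then for every $t\in(0,T]$,*
$$H(f^N_t|\rho_t^{\otimes N})\sim\Big(\frac ds-1\Big)\frac{\mathfrak b}2\,N^{2-d/s}\int\rho_t^2,$$
*and $\operatorname{Law}(X_1(t))=\rho_t+N^{1-d/s}\rho^{(1)}_t+o(N^{1-d/s})$ in $H^{-m}$.*

**Theorem 3.** *Let $d/2<s<d$. Let $g$ be either $G$ on $\mathbb R^d$ or the corresponding periodic Riesz kernel on $\mathbb T$. For every bounded probability density $\rho$,*
$$\log Z(g)\sim\frac{\mathfrak b}2\,N^{2-d/s}\int\rho^2 .$$

The dynamical results concern the torus and constant diffusivity. We do not determine the fluctuations around a corrected centring when $s>2d/3$.

### 1.4 Method

The pair energy $g/N$ equals the temperature at distance of order $\varepsilon$. A fraction of order $\delta$ of the particles have a neighbour that close. These pairs change the pressure by the second virial term $-\delta\mathfrak b\rho^2/2$, and $\delta=N^{-1/2}$ exactly when $s=2d/3$.

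Section 2 computes partition functions by a cavity argument that needs no Fourier positivity. Section 3 inserts this into the modulated free energy method [1, 8]. As in [3, 14], the commutator is treated as a perturbation of $g$ inside the partition function. This suffices for part 1 of Theorem 1.

Parts 2 and 3 require local equilibrium up to an entropy $o(a_N)$, which is proved in Section 4. The scheme follows the entropy methods of hydrodynamic limits [6, 16], but independent initial data have entropy of order $a_N$ relative to local equilibrium. We show that all of this excess is dissipated on the time scale $\varepsilon^2$. The proof is a lower bound on the dissipation, in the spirit of [11].

Constants $C$ do not depend on $N\ge3$ unless indicated. We fix a smooth, radially nonincreasing $\zeta$ with $\zeta=1$ on $\{|z|\le1\}$ and $\zeta=0$ on $\{|z|\ge2\}$.

## 2. Partition functions

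In this section $\rho$ is a bounded probability density on $\mathbb T$ or $\mathbb R^d$, and all kernels are symmetric. Write $\|\cdot\|_2$ for the norm of $L^2(\rho)$ or $L^2(\rho^{\otimes2})$, and
$$K\rho=\int K(\cdot,y)\rho(dy),\qquad\|K\|_*=\sup_x\int|K(x,y)|\rho(dy).$$
Then
$$U[K]=\frac1N\sum_{i<j}K(x_i,x_j)-\sum_iK\rho(x_i)+\frac N2\langle K\rho,\rho\rangle.\tag{2.1}$$
Put $\bar K(x,y)=K(x,y)-K\rho(x)-K\rho(y)+\langle K\rho,\rho\rangle$ and $\bar U[K]=N^{-1}\sum_{i<j}\bar K(x_i,x_j)$. From (2.1),
$$|U[K]-\bar U[K]|\le\tfrac32\|K\|_*,\qquad\text{and}\qquad U[K]\ge-N\|K\|_*\ \text{ if }K\ge0.\tag{2.2}$$

**Lemma 2.1.** *Let $K$ be bounded, with $K\ge-1/2$ and $\|K\|_*\le1/6$. Then*
$$-\tfrac14\le\log Z(K)\le\tfrac14+4\|K\|_2^2.\tag{2.3}$$
*Let $\mathbb E_K$ denote expectation under the probability measure proportional to $e^{-\bar U[K]}\rho^{\otimes N}$. For every kernel $K'$,*
$$\Big|\mathbb E_K\bar U[K']-\frac N2\iint K'(e^{-K/N}-1)\,d\rho^{\otimes2}\Big|\le C\sqrt N\,(1+\|K\|_2)\|K'\|_*.\tag{2.4}$$

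*Proof.* We have $\bar K\ge-1$ and $\|\bar K\|_2\le\|K\|_2$. By Schur's test, $\bar K$ has operator norm at most $1/6$ on $L^2(\rho)$.

Let $V=N^{-1}\sum_{j\ge2}\bar K(\cdot,x_j)$, so that $V\ge-1$ and $\int V\,d\rho=0$. Given $x_2,\dots,x_N$, the density of $x_1$ with respect to $\rho$ is $p=e^{-V}/\int e^{-V}d\rho$. The denominator is at least $1$ by Jensen's inequality, and $u\mapsto e^{-u}$ is $e$-Lipschitz on $[-1,\infty)$. Hence
$$p\le e,\qquad\|p-1\|_2\le e\|V\|_2 .$$
Expand the square and use exchangeability:
$$\mathbb E_K\|V\|_2^2=\frac{N-1}{N^2}\,\mathbb E_K\|\bar K(\cdot,x_1)\|_2^2+\frac{N-2}N\,\mathbb E_K(\bar KV)(x_1).$$
The first term is at most $e\|K\|_2^2/N$. Since $\bar KV$ has $\rho$-mean zero,
$$\mathbb E_K(\bar KV)(x_1)=\mathbb E_K\int(\bar KV)(p-1)\,d\rho\le\frac e6\,\mathbb E_K\|V\|_2^2 .$$
As $e/6<1/2$, we get $\mathbb E_K\|V\|_2^2\le2e\|K\|_2^2/N$. Therefore
$$-\mathbb E_K\bar U[K]=-\frac N2\,\mathbb E_K\int V(p-1)\,d\rho\le e^2\|K\|_2^2 .$$
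Applied to $\lambda K$ with $0<\lambda\le1$, this gives $\frac d{d\lambda}\log\int e^{-\lambda\bar U[K]}d\rho^{\otimes N}\le e^2\lambda\|K\|_2^2$. Integration, Jensen's inequality and (2.2) yield (2.3).

Next let $V'=N^{-1}\sum_{j\ge3}\bar K(\cdot,x_j)$. It also satisfies $\mathbb E_K\|V'\|_2^2\le C\|K\|_2^2/N$. Given $x_3,\dots,x_N$, the density of $(x_1,x_2)$ is proportional to
$$\exp\big(-\bar K(x,y)/N-V'(x)-V'(y)\big).$$
The exponent has mean zero and is at most $2$. So the normalizing constant lies in $[1,\,1+C(\|V'\|_2+1/N)]$.

Let $q_1$ and $q_2$ be the one- and two-particle densities with respect to $\rho$ and $\rho^{\otimes2}$. It follows that
$$|q_2(x,y)-e^{-K(x,y)/N}|\le\gamma(x)+\gamma(y),\qquad\gamma(x)=C\,\mathbb E_K\big[|V'(x)|+\|V'\|_2+1/N\big].$$
Moreover $\|\gamma\|_2+\|q_1-1\|_2\le C(1+\|K\|_2)/\sqrt N$. Now (2.4) follows from the identity
$$\mathbb E_K\bar U[K']=\frac{N-1}2\Big(\iint K'(q_2-1)\,d\rho^{\otimes2}-2\int K'\rho\,(q_1-1)\,d\rho\Big).\qquad\square$$

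Fix $A<\infty$. Call $K$ *admissible* if
$$K\ge-\tfrac12,\qquad\|K\|_*\le\tfrac16,\qquad|K(x,y)|\le A|x-y|^{-s}.$$
A kernel $K$, possibly depending on $N$, has *profile* $K_\infty$ if $N^{-1}K(x,x+\varepsilon z)\to K_\infty(x,z)$ almost everywhere. For example, $g$ has profile $G$, and a fixed bounded kernel has profile $0$.

**Proposition 2.2.** *For admissible $K$, we have $\log Z(K)\le Ca_N$ with $C=C(d,s,A,\|\rho\|_\infty)$. If $s>d/2$ and $K$ has profile $K_\infty$, then*
$$\frac{\log Z(K)}{a_N}\longrightarrow\Theta(K_\infty):=\frac12\iint\rho(x)^2\,\vartheta(K_\infty(x,z))\,dz\,dx .$$

*Proof.* For $M\ge3$, direct integration gives
$$\|K\wedge M\|_2^2\le Ca_M,\qquad\|(K-M)_+\|_*\le CM^{1-d/s}.$$
Taking $M=N$, the first claim follows from (2.2) and (2.3).

Now let $s>d/2$ and fix $L>1$. Put $K_0=K\wedge(N/L)$ and $K_1=K\wedge(LN)$. By (2.3),
$$|\log Z(K_0)|\le1+CL^{d/s-2}a_N .$$
For large $N$ we also have
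$$|\log Z(K)-\log Z(K_1)|\le1+CN\|K-K_1\|_*\le1+CL^{1-d/s}a_N .$$
Here the upper bound on $\log Z(K)$ uses (2.2). The lower bound uses Jensen's inequality under $\mathbb E_{K_1}$ and (2.4).

Interpolate by $K_\lambda=K_0+\lambda(K_1-K_0)$, and apply (2.4) to $K_\lambda$ with $K'=K_1-K_0$. The error is at most $C_L\sqrt{Na_N}\,\delta=C_La_N\sqrt\delta$. Integrating over $\lambda\in[0,1]$ gives
$$\log Z(K_1)-\log Z(K_0)=\frac{N^2}2\iint\big[\vartheta(K_1/N)-\vartheta(K_0/N)\big]d\rho^{\otimes2}+o(a_N).$$
We have $0\le\vartheta(K_0/N)\le(K_0/N)^2$ and $0\le\vartheta(K/N)-\vartheta(K_1/N)\le(K-K_1)/N$. Let $N\to\infty$ and then $L\to\infty$. Since $1<d/s<2$, we obtain
$$\log Z(K)=\frac{N^2}2\iint\vartheta(K/N)\,d\rho^{\otimes2}+o(a_N).$$
Finally substitute $y=x+\varepsilon z$ and use $N^2\varepsilon^d=a_N$. The function $\vartheta(K/N)$ is dominated by $C\min(G,G^2)\in L^1(dz)$, and translations are continuous in $L^1$. This gives the limit. $\square$

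**Proof of Theorem 3.** Write $g=c\int_0^\infty t^{(d-s)/2-1}p_t\,dt$, where $p_t$ is the heat kernel (minus $1$ on the torus). Split the integral at a small time. Up to an additive constant, which changes $U$ by $O(1)$, this gives $g=g_0+W$. Here $g_0\ge0$ is admissible with profile $G$ and $\|g_0\|_*\le1/12$, while $W$ is bounded and positive semidefinite.

Since $U[W]\ge-W(0)/2$, we have $\log Z(g)\le\log Z(g_0)+C$. Conversely, for small $\theta>0$ the kernel $g_0-\theta W$ is admissible with profile $G$. Convexity of $\log Z$ gives
$$\log Z(g_0+W)\ge\log Z(g_0)-\theta^{-1}\big[\log Z(g_0-\theta W)-\log Z(g_0)\big].$$
Proposition 2.2 concludes the proof. $\square$

## 3. The free energy

Replace $g$ by $G\,\zeta(\cdot/r_0)$ with $r_0$ small, and move the smooth difference of the forces into $B$. This difference vanishes at $0$, so (1.1), (1.2) and $\mathcal A_t$ are unchanged. From now on we may therefore assume
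$$0\le g\le G,\quad g=G\text{ on }\{|x|\le r_0\},\quad|x||\nabla g|\le C(g+1),\quad\sup_{t\le T}\|g*\rho_t\|_\infty\le\tfrac1{30}.$$
At time $t$, the quantities $U$, $Z$ and $\Theta$ refer to $\rho_t$. With a fixed $A$, the kernels $2g$ and $g+K$ are admissible whenever $|K|\le(g+1)/10$.

On $\mathbb T^N$, define $\mathcal H=N^{-1}\sum_{i<j}g(x_i-x_j)$ and $\beta=(B\mu^N(x_i))_i$. Write $f=f^N$ and
$$\mathcal F(t)=\int f_t\log f_t+\int\mathcal Hf_t .$$

**Lemma 3.1.** *Equation (1.1) has a unique global strong solution, and it has no collisions. There is a vector field $S\in L^2(f_t\,dx\,dt)$ with the following properties.*

*(a) For all $t$, $\ \mathcal F(t)+\int_0^t\mathbb E[S\cdot(S-\beta)]\le\mathcal F(0)$.*

*(b) For Lipschitz $\Psi(t,x)$, $\ \mathbb E\Psi_t-\mathbb E\Psi_0=\int_0^t\mathbb E[\partial_t\Psi-\nabla\Psi\cdot(S-\beta)]$.*

*(c) For almost every $t$ and every Lipschitz field $\Xi$ with $|\Xi\cdot\nabla\mathcal H|\le C_\Xi(1+\mathcal H)$,*
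$$\mathbb E[\Xi\cdot S]=\mathbb E[\Xi\cdot\nabla\mathcal H-\operatorname{div}\Xi].$$

*Proof.* Here $N$ is fixed. Suppose the minimal distance $r$ between particles is small. Join particles at distance at most $r_0/N$, and take the component of a closest pair. Its diameter is less than $r_0$. Cut it by a hyperplane that is orthogonal to the pair and separates it.

Sum the normal components of the forces on the particles of this component lying on one side. Their mutual forces cancel, the forces across the cut have a common sign, and the forces from other components are bounded. Hence $|\nabla\mathcal H|\ge c_Nr^{-s-1}-C_N$. Since $|\Delta\mathcal H|\le C_Nr^{-s-2}$, we get
$$\Delta\mathcal H-|\nabla\mathcal H|^2+\beta\cdot\nabla\mathcal H\le C_N .$$
So $\mathcal H$ is a Lyapunov function, and the first assertion follows.

Take smooth even $g^n$ with $0\le g^n\le g$ and $g^n=g$ for $|x|\ge1/n$. The corresponding densities $f^n$ are smooth and positive. They satisfy (a)–(c) with $S^n=\nabla\log f^n+\nabla\mathcal H^n$. The two processes agree until two particles come within distance $1/n$, so $f^n_t\to f_t$ in $L^1$.

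By (a), $\sqrt{f^n}S^n$ is bounded in $L^2$. Let $Y$ be a weak limit point, and set $S=Y/\sqrt f$ on $\{f>0\}$. Along the subsequence, $f^nS^n\to fS$ weakly in $L^1$. Lower semicontinuity gives (a), and (b) passes to the limit. So does (c) for fields supported away from collisions.

For general $\Xi$, apply (c) to $\zeta(\mathcal H/n)\Xi$. The extra term $n^{-1}\zeta'(\mathcal H/n)\,\Xi\cdot\nabla\mathcal H$ is bounded and tends to zero pointwise, and $\mathbb E\mathcal H<\infty$ by (a). $\square$

Set $u=\log\rho+g*\rho$ and $v=\nabla u-B\rho$, so that $\partial_t\rho=\operatorname{div}(\rho v)$. Define
$$\mathcal E(t)=H(f_t|\rho_t^{\otimes N})+\mathbb EU[g],\qquad R=S-(\nabla u(x_i))_i,\qquad I(t)=\mathbb E|R|^2,$$
and $\bar\beta=(B\rho(x_i))_i$. For a smooth vector field $w$, let
$$k_w(x,y)=(w(x)-w(y))\cdot\nabla g(x-y).$$
Then $|k_w|\le C\|\nabla w\|_\infty(g+1)$, and integration by parts gives
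$$k_w\rho=w\cdot\nabla g*\rho-g*\operatorname{div}(\rho w).\tag{3.1}$$

The next lemma is the inequality of [1], with an added smooth drift.

**Lemma 3.2.** *For all $t\le T$,*
$$\mathcal E(t)\le\int_0^t\mathbb E\big[-|R|^2+R\cdot(\beta-\bar\beta)-U[k_v]\big].\tag{3.2}$$

*Proof.* We have $\mathcal E(0)=-\frac12\langle g*\rho_0,\rho_0\rangle\le0$ and $\mathcal E=\mathcal F-N\mathbb E\langle u,\mu^N\rangle+\frac N2\langle g*\rho,\rho\rangle$. By Lemma 3.1(a) and (b),
$$\mathcal E(t)\le\int_0^t\Big(-\mathbb E[R\cdot(S-\beta)]-N\mathbb E\langle\partial_tu,\mu^N\rangle+N\langle g*\rho,\partial_t\rho\rangle\Big).$$
Write $S-\beta=R-(\beta-\bar\beta)+\mathbf v$, where $\mathbf v=(v(x_i))_i$. By Lemma 3.1(c) and (2.1),
$$\mathbb E[R\cdot\mathbf v]=\mathbb EU[k_v]+N\mathbb E\langle k_v\rho-\operatorname{div}v-v\cdot\nabla u,\mu^N\rangle-\frac N2\langle k_v\rho,\rho\rangle .$$
By (3.1), $k_v\rho-\operatorname{div}v-v\cdot\nabla u=-\partial_tu$ and $\frac12\langle k_v\rho,\rho\rangle=-\langle g*\rho,\partial_t\rho\rangle$. Substituting gives (3.2). $\square$

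Fix an integer $m_0>d/2$, and let $J$ be the bounded kernel of the $H^{-m_0}$ inner product. Then
$$D:=N\|\mu^N-\rho\|_{H^{-m_0}}^2=2U[J]+J(0,0),\qquad|\beta-\bar\beta|^2\le CD.\tag{3.3}$$

**Proposition 3.3.** *Uniformly in $t\le T$ and in kernels $K$ with $|K|\le g+1$,*
$$|\mathcal E(t)|+H(f_t|\rho_t^{\otimes N})+\mathbb E|U[K]|+\mathbb ED+\int_0^TI\le Ca_N.\tag{3.4}$$

*Proof.* Write $H=H(f_t|\rho_t^{\otimes N})$. We combine Proposition 2.2 with the entropy inequality $\mathbb E\Phi\le H+\log\int e^\Phi d\rho^{\otimes N}$.

The choice $\Phi=-U[2g]$ gives $H\le2\mathcal E+Ca_N$. For admissible $K'$, the choice $\Phi=U[K']_-$ gives $\mathbb EU[K']_-\le H+Ca_N$. Now
$$\tfrac1{10}|U[K]|\le U[g]+U[g+K/10]_-+U[g-K/10]_- ,$$
and $\mathbb EU[g]\le\mathcal E$. Hence $\mathbb E|U[K]|\le C(\mathcal E+Ca_N)$.

Apply this to multiples of $k_v$ and $J$. Then (3.2) and (3.3) give
$$\mathcal E(t)+\frac12\int_0^tI\le C\int_0^t(\mathcal E+Ca_N).$$
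Gronwall's lemma completes the proof. $\square$

## 4. Local equilibrium at scale $\varepsilon$

Throughout this section $s>d/2$. Let $Q_t=Z(g)^{-1}e^{-U[g]}\rho_t^{\otimes N}$ and
$$h_N(t)=\frac{H(f_t|Q_t)}{a_N}=\frac{\mathcal E(t)}{a_N}+\frac{\mathfrak b}2\int\rho_t^2+o(1).\tag{4.1}$$
We know that $0\le h_N\le C$. Our goal is to prove $h_N(t)\to0$ for $t>0$.

The entropy inequality now reads
$$\mathbb E\Phi\le a_Nh_N(t)+\log\int e^\Phi\,dQ_t.\tag{4.2}$$
If $|K|\le(g+1)/10$ and $K$ has profile $K_\infty$, then (4.2) and Proposition 2.2 give
$$-\mathbb EU[K]/a_N\le h_N(t)+\Theta(G+K_\infty)-\Theta(G)+o(1).\tag{4.3}$$
The errors in (4.1) and (4.3) are bounded uniformly in $t$, so they may be integrated in time.

### 4.1 Clusters

Join $i$ and $j$ when $|x_i-x_j|\le r$. Let $A_n(r)$ be the union of the components of size at least $n$, and put
$$Y_n(r)=|A_n(r)|+\frac1N\sum_{i<j:\ \{i,j\}\cap A_n(r)\ne\emptyset}g(x_i-x_j).$$

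**Lemma 4.1.** *If $n\in\{2,3\}$ and $Nr^d$ is small enough, then $\log\int e^{Y_n(r)}dQ_t\le CN(Nr^d)^{n-1}$.*

*Proof.* We use the classical correlation bound for nonnegative potentials; compare [10]. Write $Q_t=z_N^{-1}e^{-\mathcal H}\nu^{\otimes N}$, where $\nu\propto e^{g*\rho}\rho$ is a bounded probability density and
$$z_k=\int\exp\Big(-\frac1N\sum_{i<j\le k}g(x_i-x_j)\Big)d\nu^{\otimes k}.$$
Jensen's inequality in the last variable gives $z_k\ge e^{-\|g*\nu\|_\infty}z_{k-1}$.

On the event $\{A_n(r)=A\}$, the factor $e^{Y_n(r)}$ cancels every interaction involving $A$. The contribution of this event is therefore at most
$$e^{|A|}\,\frac{z_{N-|A|}}{z_N}\ \nu^{\otimes A}\big(\text{all components of }(x_i)_{i\in A}\text{ have size}\ge n\big).$$
The prefactor is at most $C^{|A|}$. By Cayley's formula, $k$ independent points are connected with probability at most $k^{k-2}(Cr^d)^{k-1}$. Sum over all families of components, ignoring their disjointness. This gives
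$$\log\int e^{Y_n(r)}dQ_t\le\sum_{k\ge n}\binom NkC^kk^{k-2}(Cr^d)^{k-1}\le CN(Nr^d)^{n-1}.\qquad\square$$

Set $\ell=\varepsilon\log N$. Then $N(N\ell^d)^2=a_N\delta(\log N)^{2d}=o(a_N)$. By (4.2), for fixed $L$ and uniformly in $t$,
$$\mathbb EY_2(L\varepsilon)\le C_La_N,\qquad\mathbb EY_3(2\ell)\le a_Nh_N(t)+o(a_N).\tag{4.4}$$

### 4.2 Close pairs

Let $z_{ij}=(x_j-x_i)/\varepsilon$, using the shortest representative of $x_j-x_i$. Let $d_{ij}$ be the distance from $\{x_i,x_j\}$ to the other particles, and set
$$\chi_{ij}=\min\{1,(d_{ij}/\ell-1)_+\}.$$
Define two measures on $\mathbb T\times\mathbb R^d$, counting all pairs and isolated pairs respectively:
$$\pi_t(\varphi)=\frac1{a_N}\mathbb E\sum_{i\ne j}\varphi(x_i,z_{ij}),\qquad\pi^\circ_t(\varphi)=\frac1{a_N}\mathbb E\sum_{i\ne j}\chi_{ij}\,\varphi(x_i,z_{ij}).$$
For $\varphi\in C_c(\mathbb T\times\mathbb R^d)$, put $[\varphi]=\sup|\varphi|/G$ and
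$$K_\varphi(x,y)=\frac N2\Big(\varphi\big(x,\tfrac{y-x}\varepsilon\big)+\varphi\big(y,\tfrac{x-y}\varepsilon\big)\Big).$$

In the next two lemmas the errors are uniform in $t$. They are also uniform over compact families of test functions with a common compact support.

**Lemma 4.2.** *With $C$ independent of $\varphi$,*
$$2\,\mathbb EU[K_\varphi]/a_N=\pi_t(\varphi)-\iint\rho_t^2\varphi+o(1),\tag{4.5}$$
$$\Big|\pi_t(\varphi)-\iint\rho_t^2\varphi\Big|\le C[\varphi]+o(1),\tag{4.6}$$
$$|\pi_t(\varphi)-\pi_t^\circ(\varphi)|\le2[\varphi]\,h_N(t)+o(1).\tag{4.7}$$

*Proof.* Uniformly in $x$, we have $K_\varphi\rho(x)/\delta\to\rho(x)\int\varphi(x,z)\,dz$. Also $\mathbb E\|\mu^N-\rho\|^2_{H^{-m_0}}\le C\delta\to0$. Inserting these facts in (2.1) gives (4.5).

For large $N$ we have $|K_\varphi|\le[\varphi]\,g$, so (4.6) follows from (4.5) and (3.4).

If $\varphi(x_i,z_{ij})\ne0$ and $\chi_{ij}<1$, then $i,j\in A_3(2\ell)$ for large $N$. Since $G(z_{ij})=g(x_i-x_j)/N$ for these pairs, (4.7) follows from (4.4). $\square$

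Let $\xi\in C_c^\infty(\mathbb T\times\mathbb R^d;\mathbb R^d)$ satisfy $\xi(x,0)=0$. Define a vector field $\Xi$ on $\mathbb T^N$ by
$$\Xi\cdot\nabla=\sum_{i<j}\chi_{ij}\,\xi(x_i,z_{ij})\cdot(\nabla_j-\nabla_i).$$

**Lemma 4.3.** *For large $N$ and almost every $t$,*
$$\mathbb E|\Xi|^2\le a_N\pi^\circ_t(|\xi|^2),\qquad\frac\varepsilon{a_N}\mathbb E[\Xi\cdot R]=\pi_t^\circ(\xi\cdot\nabla G-\operatorname{div}_z\xi)+o(1).$$

*Proof.* Suppose $\xi$ is supported in $\{|z|\le L\}$ and $L\varepsilon<\ell$. Call a pair *active* if $\chi_{ij}>0$ and $|z_{ij}|\le L$. Active pairs are disjoint, are at mutual distance at least $\ell$, and lie in $A_2(L\varepsilon)$. Disjointness and exchangeability give the first claim.

The field $\Xi$ is Lipschitz. We have $|\nabla\chi_{ij}|\le C/\ell$, and $|\nabla g(x)|\le C(g(x)+1)/\ell$ for $|x|\ge\ell$. Separate the force inside each active pair from the forces due to other particles. Almost everywhere, this gives
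$$\varepsilon\,\Xi\cdot\nabla\mathcal H=2\sum_{i<j}\chi_{ij}(\xi\cdot\nabla G)(x_i,z_{ij})+O(\varepsilon/\ell)\,Y_2(L\varepsilon),$$
$$\varepsilon\operatorname{div}\Xi=2\sum_{i<j}\chi_{ij}(\operatorname{div}_z\xi)(x_i,z_{ij})+O(\varepsilon/\ell)\,Y_2(L\varepsilon).$$
Also $|\Xi\cdot(\nabla u(x_i))_i|\le CY_2(L\varepsilon)$. Since $|\xi\cdot\nabla G|\le CG$, Lemma 3.1(c) applies. By (4.4), the total error after division by $a_N$ is $O(1/\log N)$. $\square$

For $L\ge2$, let $\zeta_L(z)=\zeta(z/L)-\zeta(Lz)$. This cutoff is supported in an annulus and tends to $1$ away from the origin as $L\to\infty$.

**Lemma 4.4.** *Vaguely on $[0,T]\times\mathbb T\times(\mathbb R^d\setminus\{0\})$,*
$$\pi^\circ_t(dx\,dz)\,dt\longrightarrow\rho_t(x)^2e^{-G(z)}\,dx\,dz\,dt .$$

*Proof.* The measures are locally bounded by (4.6). Let $\pi^\circ$ be a subsequential limit, and let $\xi(t,x,z)$ be smooth with compact support away from $z=0$. Lemma 4.3, the Cauchy–Schwarz inequality and $\int_0^T I\le Ca_N$ give
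$$\Big|\int_0^T\pi^\circ_t(\xi\cdot\nabla G-\operatorname{div}_z\xi)\,dt\Big|\le C\varepsilon+o(1).$$
Thus $\nabla_z(e^G\pi^\circ)=0$, so $\pi^\circ=\lambda(dt\,dx)\,e^{-G}dz$ for some measure $\lambda$. When $d=1$, the two half-lines carry the same $\lambda$, because exchanging $i$ and $j$ shows that $\pi^\circ$ is even in $z$.

To identify $\lambda$, apply (4.6) and (4.7) to $\varphi=\psi(t,x)\,G\zeta_L$ with $\psi$ continuous. We obtain
$$\Big|\int\psi\,d\lambda\int Ge^{-G}\zeta_L\,dz-\iint\psi\rho^2\,dx\,dt\int G\zeta_L\,dz\Big|\le C\|\psi\|_\infty ,$$
with $C$ independent of $L$. As $L\to\infty$, we have $\int G\zeta_L\to\infty$ because $s<d$. On the other hand, $\int G(1-e^{-G})<\infty$ because $d/2<s<d$. Dividing by $\int G\zeta_L$ yields $\lambda=\rho^2\,dx\,dt$. $\square$

### 4.3 The initial layer

**Lemma 4.5.** *We have*
$$\lim_{M\to\infty}\ \liminf_{N\to\infty}\ \frac1{a_N}\int_0^{M\varepsilon^2}I(t)\,dt\ \ge\ \frac{\mathfrak b}2\int\rho_0^2 .$$

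*Proof.* Write $c_0=\int\rho_0^2$ and $\mathcal L=\Delta-\nabla G\cdot\nabla$.

*Step 1: a two-body supersolution.* Fix $L\ge2$. Choose a smooth, radially nonincreasing $G_L$ with $0\le G_L\le G$, with $|\nabla G_L|\le|\nabla G|$, and with $G_L=G$ for $|z|\ge1/L$. Let $w$ be the bounded solution on $\mathbb R^d$ of
$$\partial_\tau w=2(\Delta w-\nabla G_L\cdot\nabla w),\qquad w_0=(e^{G_L}-1)\,\zeta(\cdot/L).$$
The function $w_\tau$ is radially nonincreasing. Indeed, the modulus of the associated diffusion is a one-dimensional diffusion, and so is stochastically monotone in its starting point. Hence $\nabla G\cdot\nabla w\ge\nabla G_L\cdot\nabla w$, that is, $\partial_\tau w\ge2\mathcal Lw$ away from the origin.

A centred Gaussian solution of $\partial_\tau=2\Delta$ is radially decreasing, so it is a supersolution of the equation for $w$. Therefore
$$0\le w_\tau(z)\le C_L(1+\tau)^{-d/2}\exp\Big(-\frac{|z|^2}{8(1+\tau)}\Big).\tag{4.8}$$
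The integral $\int w_\tau e^{-G_L}$ is constant in $\tau$. By (4.8), $\int w_MG=O(M^{-s/2})$ and $[w_M]=O(M^{(s-d)/2})$. Since $0\le1-e^{-G_L}\le G$, it follows that as $M\to\infty$,
$$[w_M]\to0,\qquad\int w_M\to\int w_0e^{-G_L}.\tag{4.9}$$

Fix $M$. For $\Lambda\ge2L$, put $\varphi_\tau=\zeta(\cdot/\Lambda)\log(1+w_\tau)$. The supersolution property, (4.8) and interior parabolic estimates give, for $\tau\le M$,
$$\tfrac12\partial_\tau\varphi-\mathcal L\varphi-|\nabla\varphi|^2\ge-\omega_\Lambda,\qquad\omega_\Lambda=Ce^{-c\Lambda^2}\zeta\big(\cdot/(2\Lambda)\big).\tag{4.10}$$
Here $c$ and $C$ depend on $L$ and $M$. In particular $\int\omega_\Lambda+[\omega_\Lambda]\to0$ as $\Lambda\to\infty$.

*Step 2: two formulas for the flux.* Set $t=\varepsilon^2\tau$. Let $\Xi$ be the field of Lemma 4.3 for $\xi=\nabla\varphi_\tau$, which vanishes at $z=0$ by radial symmetry. Put $F(\tau)=\varepsilon\,\mathbb E[\Xi\cdot R]/a_N$. By Lemma 4.3,
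$$F(\tau)=-\pi^\circ_t(\mathcal L\varphi_\tau)+o(1).\tag{4.11}$$

Next let $\Psi_t=\sum_{i<j}\chi_{ij}\varphi_\tau(z_{ij})$, so that $\mathbb E\Psi_t=\frac12a_N\pi_t^\circ(\varphi_\tau)$. Then $\varepsilon\nabla\Psi=\Xi+\Xi'$, where
$$\Xi'=\varepsilon\sum_{i<j}\varphi_\tau(z_{ij})\nabla\chi_{ij}.$$
Almost everywhere, only active pairs contribute to $\Xi'$. Each term involves only particles within $2\ell$ of its pair. Since active pairs are $\ell$-separated, each particle occurs in a bounded number of terms. By (4.4),
$$\mathbb E|\Xi'|^2\le C(\varepsilon/\ell)^2a_N,\qquad\mathbb E\sum_i|\nabla_i\Psi|\le Ca_N/\varepsilon .$$

Apply Lemma 3.1(b) to $\Psi$ on $[0,M\varepsilon^2]$. The components of $S-\beta-R$ are bounded, so they contribute $O(\varepsilon a_N)$. The term $\varepsilon^{-1}\Xi'\cdot R$ contributes $O(a_N\varepsilon/\ell)$, by the Cauchy–Schwarz inequality and (3.4). Hence
$$\int_0^MF\,d\tau=\tfrac12\pi_0^\circ(\varphi_0)-\tfrac12\pi^\circ_{M\varepsilon^2}(\varphi_M)+\tfrac12\int_0^M\pi_t^\circ(\partial_\tau\varphi)\,d\tau+o(1).\tag{4.12}$$

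*Step 3: the lower bound.* Expanding $\mathbb E|\varepsilon R-\Xi|^2\ge0$ gives
$$\varepsilon^2I(t)/a_N\ge2F(\tau)-\pi_t^\circ(|\nabla\varphi_\tau|^2).$$
Integrate in $\tau$, using (4.11) for one copy of $F$ and (4.12) for the other. By (4.10) and $\pi^\circ\le\pi$,
$$\frac1{a_N}\int_0^{M\varepsilon^2}I\,dt\ge\tfrac12\pi_0^\circ(\varphi_0)-\tfrac12\pi_{M\varepsilon^2}(\varphi_M)-\int_0^M\pi_t(\omega_\Lambda)\,d\tau+o(1).$$
The initial positions are independent and $N\ell^d\to0$, so $\pi_0^\circ(\varphi_0)\to c_0\int\log(1+w_0)$. Bound the other two terms by (4.6), using $0\le\varphi_M\le w_M$.

Let $N\to\infty$, then $\Lambda\to\infty$, then $M\to\infty$. By (4.9), the left side in the lemma is at least
$$\frac{c_0}2\int\big[\log(1+w_0)-w_0e^{-G_L}\big]\,dz .$$
The integrand is nonnegative because $0\le w_0\le e^{G_L}-1$. It equals $\vartheta(G)$ for $1/L\le|z|\le L$. Letting $L\to\infty$ proves the lemma. $\square$

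### 4.4 Vanishing of the relative entropy

For a smooth field $w$, the kernel $k_w$ has profile $k_{w,\infty}(x,z)=(z\cdot\nabla)w(x)\cdot\nabla G(z)$. Since $(1-e^{-G})\nabla G=\nabla[\vartheta(G)]$, integration by parts gives
$$\int k_{w,\infty}(x,z)\,(1-e^{-G(z)})\,dz=-\mathfrak b\operatorname{div}w(x).\tag{4.13}$$
The boundary terms at $0$ and at infinity vanish because $d/2<s<d$.

**Proposition 4.6.** *For every $t\in(0,T]$, we have $h_N(t)\to0$.*

*Proof.* Let $\bar h=\limsup_Nh_N$, which is bounded and nonnegative. We estimate the terms of (3.2), using the reverse Fatou lemma for time integrals of $h_N$.

*The dissipation and the smooth drift.* On $[0,M\varepsilon^2]$, the term $R\cdot(\beta-\bar\beta)$ contributes $O(\varepsilon\sqrt M\,a_N)$, by (3.3) and (3.4). At later times, use $-|R|^2+R\cdot(\beta-\bar\beta)\le CD$. Applying (4.3) to a small multiple of $-J$, whose profile is $0$, gives $\mathbb ED/a_N\le Ch_N+o(1)$. Letting $M\to\infty$ and using Lemma 4.5, we obtain
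$$\limsup_N\frac1{a_N}\int_0^t\mathbb E\big[-|R|^2+R\cdot(\beta-\bar\beta)\big]\le-\frac{\mathfrak b}2\int\rho_0^2+C\int_0^t\bar h.\tag{4.14}$$

*The commutator.* Let $\varphi=\zeta_Lk_{v,\infty}$. This function is even in $z$, and $[\varphi]\le C$ independently of $L$. By (4.5), (4.7) and Lemma 4.4,
$$\limsup_N\frac1{a_N}\int_0^t-\mathbb EU[K_\varphi]\le\frac12\int_0^t\!\iint\rho^2\varphi\,(1-e^{-G})+C\int_0^t\bar h .$$
The kernel $k_v-K_\varphi$ is bounded by $C(g+1)$ and has profile $(1-\zeta_L)k_{v,\infty}$. Hence (4.3) gives, for a small $\theta>0$ independent of $L$,
$$-\frac{\theta}{a_N}\mathbb EU[k_v-K_\varphi]\le h_N+\Theta\big(G+\theta(1-\zeta_L)k_{v,\infty}\big)-\Theta(G)+o(1).$$
The difference of the two $\Theta$ terms tends to zero as $L\to\infty$, by dominated convergence. Now use (4.13) and $\frac d{dt}\int\rho^2=\int\rho^2\operatorname{div}v$. We get
$$\limsup_N\frac1{a_N}\int_0^t-\mathbb EU[k_v]\le-\frac{\mathfrak b}2\Big(\int\rho_t^2-\int\rho_0^2\Big)+C\int_0^t\bar h.\tag{4.15}$$

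Insert (4.14) and (4.15) into (3.2), and use (4.1). All terms containing $\mathfrak b$ cancel, leaving $\bar h(t)\le C\int_0^t\bar h$ for $t>0$. Gronwall's lemma gives $\bar h=0$ on $(0,T]$. $\square$

**Corollary 4.7.** *Suppose $|K|\le C(g+1)$ and $K$ has profile $K_\infty$. For every $t\in(0,T]$,*
$$\frac{U[K]}{a_N}\longrightarrow-\frac12\iint\rho_t^2\,K_\infty\,(1-e^{-G})\,dz\,dx\qquad\text{in }L^1(\mathbb P).$$

*Proof.* Call the right side $\lambda$, and put $\Phi=U[K]-a_N\lambda$. For small $\theta>0$, Proposition 2.2 and Taylor's formula give
$$\frac1{a_N}\log\int e^{\pm\theta\Phi}dQ_t\longrightarrow\Theta(G\mp\theta K_\infty)-\Theta(G)\mp\theta\lambda=O(\theta^2).$$
The remainder is finite because $G^2e^{-G/2}$ is integrable. By (4.2),
$$\theta\,\mathbb E|\Phi|/a_N\le h_N(t)+C\theta^2+o(1).$$
Let $N\to\infty$ and then $\theta\to0$. $\square$

## 5. Proofs of Theorems 1 and 2

Put $\bar\mu=\mu^N-\rho$. Itô's formula, the oddness of $\nabla g$ and (3.1) give, for smooth $\varphi$,
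$$\langle\varphi,\bar\mu_t\rangle=\langle\varphi,\bar\mu_0\rangle+\int_0^t\langle\mathcal A_{t'}\varphi,\bar\mu_{t'}\rangle\,dt'+\mathcal M_t(\varphi)+\int_0^t\mathcal R_{t'}(\varphi)\,dt',$$
where
$$\mathcal M_t(\varphi)=\frac{\sqrt2}N\sum_i\int_0^t\nabla\varphi(X_i)\cdot dW_i,\qquad\mathcal R(\varphi)=-\frac1NU[k_{\nabla\varphi}]+\langle\nabla\varphi\cdot B\bar\mu,\bar\mu\rangle .$$
By Duhamel's formula,
$$\bar\mu=\mathcal S\Big(\bar\mu_0+\mathcal M+\int_0^\cdot\mathcal R\Big),\qquad\langle\varphi,(\mathcal SY)_t\rangle:=\langle\varphi,Y_t\rangle+\int_0^t\langle\mathcal A_{t'}P_{t',t}\varphi,Y_{t'}\rangle\,dt'.\tag{5.1}$$
Fix $m_1>m_0+d+1$. By the Appendix, $\mathcal S$ is a bounded linear map from $C([0,T];H^{-m_1})$ to $\mathcal C$ when $m=m(d)$ is large enough.

**The linear part.** The brackets of $\sqrt N\mathcal M$ are $2\int_0^t\langle\nabla\varphi\cdot\nabla\psi,\mu^N\rangle$. Their integrands are bounded, so the Burkholder–Davis–Gundy inequality gives
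$$\mathbb E\|\sqrt N(\mathcal M_t-\mathcal M_{t'})\|_{H^{1-m_1}}^4\le C|t-t'|^2 .$$
Also $\mathbb E\|\sqrt N\bar\mu_0\|^2_{H^{1-m_1}}\le C$. Hence $\sqrt N(\bar\mu_0+\mathcal M)$ is tight in $C([0,T];H^{-m_1})$, and its norm has bounded expectation.

By (3.4), the brackets converge in probability to the deterministic limits $2\int_0^t\langle\nabla\varphi\cdot\nabla\psi,\rho\rangle$. Apply the ordinary CLT to $\sqrt N\bar\mu_0$, and the martingale CLT to $\sqrt N\mathcal M$ conditionally on the initial positions. The two limits are Gaussian and independent. Applying $\mathcal S$ gives
$$\sqrt N\,\mathcal S(\bar\mu_0+\mathcal M)\to\eta\ \text{ in law},\qquad\mathbb E\|\mathcal S(\bar\mu_0+\mathcal M)\|_{\mathcal C}\le CN^{-1/2}.\tag{5.2}$$

**The remainder.** The second term of $\mathcal R(\varphi)$ is at most $C\|\varphi\|_{C^{m_0+1}}D/N$ in absolute value. So (3.4) gives
$$\mathbb E|\mathcal R_t(\varphi)|\le C\|\varphi\|_{C^{m_0+1}}\,a_N/N .$$
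Summing over Fourier modes yields
$$\mathbb E\Big\|\mathcal S\int_0^\cdot\mathcal R\Big\|_{\mathcal C}\le Ca_N/N.\tag{5.3}$$

Now let $s>d/2$, so that $a_N/N=\delta$. Apply Corollary 4.7 to $k_{\nabla\varphi}$ and to $J$, and use (4.13). For each $t>0$,
$$\delta^{-1}\mathcal R_t(\varphi)\longrightarrow-\frac{\mathfrak b}2\int\rho_t^2\,\Delta\varphi\qquad\text{in }L^1(\mathbb P).$$
Dominated convergence in time and over Fourier modes then gives
$$\mathbb E\Big\|\delta^{-1}\mathcal S\int_0^\cdot\mathcal R-\rho^{(1)}\Big\|_{\mathcal C}\to0.\tag{5.4}$$

**Proof of Theorem 1.** If $s<2d/3$, then $a_N=o(\sqrt N)$, and (5.1)–(5.3) give part 1. If $s=2d/3$, then $\sqrt N\delta=1$. If $s>2d/3$, then $\sqrt N\delta\to\infty$. In these two cases (5.1), (5.2) and (5.4) give parts 2 and 3. $\square$

**Proof of Theorem 2.** The upper bound is contained in (3.4). Let $s>d/2$ and $t>0$. By (4.1) and Proposition 4.6,
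$$\mathcal E(t)/a_N\to-\frac{\mathfrak b}2\int\rho_t^2 .$$
Since $z\cdot\nabla G=-sG$, the integration by parts in (4.13) gives $\int G(1-e^{-G})=\mathfrak b\,d/s$. Hence Corollary 4.7 yields
$$\mathbb EU[g]/a_N\to-\frac ds\,\frac{\mathfrak b}2\int\rho_t^2 .$$
Subtracting gives the asymptotics of $H(f_t|\rho_t^{\otimes N})=\mathcal E(t)-\mathbb EU[g]$.

Finally, $\operatorname{Law}(X_1(t))=\mathbb E\mu^N_t$, and $\bar\mu_0+\mathcal M$ is centred. Taking expectations in (5.1) and using (5.4) gives the expansion of the marginal. $\square$

## Appendix. The limiting equations

Choose $\sigma\in(0,1)$ with $\sigma>s+1-d$, so that $\int|z|^\sigma|\nabla g|<\infty$. Let $\gamma>0$ be such that $\gamma$ and $\gamma+\sigma$ are not integers. The formula $\nabla g*\psi=\int\nabla g(z)\,(\psi(\cdot-z)-\psi)\,dz$ gives
$$\|\nabla g*\psi\|_\infty\le C\|\psi\|_{C^\sigma},\qquad\|\nabla g*\psi\|_{C^\gamma}\le C\|\psi\|_{C^{\gamma+\sigma}}.$$
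By the product rule and interpolation,
$$\|\psi\,\nabla g*\psi\|_{C^\gamma}\le C\|\psi\|_\infty\|\psi\|_{C^{\gamma+\sigma}}.$$
The operator $e^{t\Delta}\operatorname{div}$ maps $C^\gamma$ to $C^{\gamma+\sigma}$ with norm $O(t^{-(1+\sigma)/2})$, which is integrable at $0$. Duhamel's formula therefore gives a unique local smooth solution of (1.2), which persists as long as it stays bounded. It has mass one, and it is positive by the maximum principle.

We claim that $g*\Delta\rho(x)\le C$ at every maximum point $x$ of $\rho_t$. If $s\le d-2$, then $\Delta g\le C$ as a measure, and the claim follows. If $s>d-2$, then $\rho(x+z)-\rho(x)=O(|z|^2)$ allows two integrations by parts:
$$g*\Delta\rho(x)=\int(\rho(x+z)-\rho(x))\,\Delta g(z)\,dz .$$
For a small fixed $r$, we have $\Delta g>0$ on $\{0<|z|<r\}$ and $\int_{|z|>r}\Delta g>0$. So the integral is at most $\int_{|z|>r}\rho(x+z)\Delta g(z)\,dz\le C$, which proves the claim.

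It follows that $\partial_t\rho\le C\rho$ at maximum points. Thus $\|\rho_t\|_\infty\le e^{Ct}\|\rho_0\|_\infty$, and the solution is global.

Finally, $\mathcal A_t-\Delta$ maps $C^{\gamma+1+\sigma}$ to $C^\gamma$, uniformly on $[0,T]$. Since $1+\sigma<2$, the same Duhamel argument constructs $P_{t',t}$. It is bounded on these Hölder spaces for arbitrarily large $\gamma$, uniformly in $0\le t'\le t\le T$.
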